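\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\pP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Stable topology of moduli spaces on Fano threefolds]{Stable topology of the moduli spaces of rank $2$ bundles on Fano threefolds}
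\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rank $2$ bundles with $c_1=0$ and large $c_2$ on a Fano threefold $X$, such as $\pP^3$ or $V_4$. We show that, in any fixed degree, all the homology of the space $\Map(X,BSU(2))$ of topological bundles comes from holomorphic bundles once $c_2$ is large, and from stable bundles if $X$ has Picard number $1$. For bundles framed along a curve, we show that a direct limit of the moduli spaces has exactly the homology of the corresponding mapping space. These are the analogues in complex dimension three of the theorems of Atiyah--Jones and of Taubes. They hold on every rationally connected threefold.
\end{abstract}

\maketitle

\section{Introduction}

The instantons on $S^4$ were described by linear algebra in \cite{AHDM}. In the same year Atiyah and Jones \cite{AJ} showed that, in any fixed degree, the homology of the framed moduli space surjects onto that of the space of all framed connections once the charge is large. They conjectured that the two spaces agree in a growing range, and this was proved in \cite{BHMM}. Taubes \cite{Ta} showed that on an arbitrary $4$-manifold they agree in the direct limit over the charge. Thus in real dimension four, instantons of large charge see the whole topology of the space of connections.

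On a projective threefold the role of instantons is played by Hermitian Yang--Mills connections \cite{DT}. The irreducible ones correspond to $\mu$-stable bundles \cite{UY}. Faenzi \cite{Fa} and Kuznetsov \cite{Ku} studied stable rank $2$ bundles on Fano threefolds which also satisfy a cohomological vanishing condition. On the intersection of two quadrics $V_4\subset\pP^5$, Qin \cite{Q} proved that this condition is automatic for $c_1=0$, $c_2=2$. He identified the compactified moduli space with a $\pP^3$-bundle over the Jacobian of a genus $2$ curve. No such description is known for large $c_2$.

In this paper we show that the theorems of Atiyah--Jones and of Taubes hold, in homology, on Fano threefolds. Let $X$ be a smooth projective rationally connected threefold with a very ample line bundle $\cO(1)$ of class $h$. For $c\in H^4(X,\Z)$, let $\mathrm{Bun}_c$ be the stack of rank $2$ bundles with trivialized determinant and $c_2=c$, and let $M_c\subset\mathrm{Bun}_c$ be the $\mu$-stable locus. Let $\cT_c$ be the union of the components of $\Map(X,BSU(2))$ on which $c_2=c$. This is the homotopy quotient of the space of all $SU(2)$-connections of charge $c$ by gauge transformations. Forgetting the holomorphic structure gives a map $\mathrm{Bun}_c\to\cT_c$.

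\begin{thm}\label{A}
Fix $c\in H^4(X,\Z)$ and $k\geq0$. For every sufficiently large integer $j$, the map
\[
H_i(\mathrm{Bun}_{c+jh^2},\Z)\to H_i(\cT_{c+jh^2},\Z)
\]
is surjective for $i\leq k$. If $\Pic(X)\simeq\Z$, the same holds with $M_{c+jh^2}$ in place of $\mathrm{Bun}_{c+jh^2}$.
\end{thm}

For $\Pic(X)\simeq\Z$ and $k=0$, this says that every topological $SU(2)$-bundle of large charge carries an irreducible Hermitian Yang--Mills connection. In higher degrees it controls the classes $\mu(\gamma)=c_2(\mathcal E)/\gamma$, where $\mathcal E$ is the universal bundle and $\gamma$ runs through a homogeneous basis of $H_{\leq3}(X,\Q)$.

\begin{cor}\label{taut}
Suppose $\Pic(X)\simeq\Z$ and fix $k$. If $c\cdot h$ is large and $\cT_c$ is not empty, then the classes $\mu(\gamma)$ generate a free graded commutative subalgebra of $H^*(M_c,\Q)$ up to degree $k$. In particular, on $V_4$ the Betti numbers of $M_c$ up to degree $k$ are, for all large $c_2$, at least the coefficients of
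\[
\frac{(1+t)^4}{(1-t^2)(1-t^4)}.
\]
\end{cor}

Our second result says that all the remaining homology disappears as the charge grows. As on $S^4$, a framing is needed to compare different charges. Let $C\subset X$ be a smooth intersection of two members of $|\cO(1)|$. On $\pP^3$ we may take a line, and on $V_4$ an elliptic quartic. Let $M^C_c$ be the moduli space of bundles in $\mathrm{Bun}_c$ with a trivialization along $C$, and let $\cT^C_c$ be its topological counterpart. For large $d$ we construct \emph{grafting maps}
\[
\sigma_d\colon M^C_c\to M^C_{c+d^2h^2},
\]
well defined up to homotopy. They cover homotopy equivalences $\cT^C_c\simeq\cT^C_{c+d^2h^2}$.

\begin{thm}\label{B}
For every $c\in H^4(X,\Z)$ there is a sequence of grafting maps $M^C_c\to M^C_{c(1)}\to M^C_{c(2)}\to\cdots$ for which the natural map
\[
\varinjlim_n H_*(M^C_{c(n)},\Z)\to H_*(\cT^C_c,\Z)
\]
is an isomorphism.
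\end{thm}

Any sequence whose degrees grow fast enough will do. Theorem \ref{precise} gives the statement at a finite stage.

Both theorems are proved by passing to symplectic bundles of high rank, of which rank $2$ bundles with trivial determinant are the first case. Let $\cB_r$ be the stack of all symplectic bundles of rank $2r$ on $X$, and let $|\cB_r|$ be its homotopy type.

\begin{thm}\label{C}
The map $\colim_r|\cB_r|\to\Map(X,BSp)$, where the colimit is taken by adding trivial bundles, is a weak homotopy equivalence.
\end{thm}

We then come back down to rank $2$. If $F$ is symplectic and $s$ is a nowhere vanishing section of $F(d)$, then $s^\perp/s$ is symplectic of rank two less. A line is always isotropic, so $s$ is subject to no equation, and the space of such $s$ satisfies an h-principle. For this reason the obstruction groups $\mathrm{Ext}^2(E,E)$ never enter the argument.

There are two things we do not prove. We do not show that the map of Theorem \ref{A} is injective at any finite charge. Also, our results concern all stable bundles, and we make no claim about the open locus cut out by the vanishing condition of \cite{Fa,Ku}.

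Let us indicate the closest earlier work. On algebraic surfaces, Li \cite{Li} computed the first two Betti numbers of the rank $2$ moduli spaces for large $c_2$. In any dimension, letting the \emph{rank} go to infinity leads to the semi-topological $K$-theory of Friedlander and Walker \cite{FW}. Voineagu \cite{Vo} computed it for rationally connected threefolds, and Gross \cite{Gr} used this to find the homology of the stack of all perfect complexes. We deduce Theorem \ref{C} from Voineagu's theorem and the homotopy fixed point theorem of \cite{BKSO}, where Hermitian and topological $K$-groups are compared with finite coefficients. The h-principle we use is due to Aumonier \cite{Au} and descends from the work of Segal \cite{Se}, Vassiliev and Mostovoy. The bundle $s^\perp/s$ is the cohomology of a monad in the sense of Horrocks. For split $F$ of rank $4$ on $\pP^3$ it is one of Ein's generalized null correlation bundles \cite{Ein}. We know of no earlier theorem of Atiyah--Jones or Taubes type for bundles of fixed rank on a threefold.

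Section 2 collects the results that we quote. Section 3 proves Theorem \ref{C}. Section 4 relates symplectic bundles of high rank to bundles of rank $2$. Section 5 proves Theorems \ref{A} and \ref{B}.

\subsection*{Notation and conventions}
\begin{itemize}
\item The ground field is $\C$, and $(X,\cO(1))$ is as above. Homology is integral unless stated otherwise.
\item Fibre products and colimits of spaces are taken in the homotopical sense.
\item A map is \emph{$k$-connected} if its homotopy fibres are $(k-1)$-connected. It is a \emph{homology $k$-equivalence} if its relative homology vanishes in degrees $\leq k$. Both classes of maps are closed under composition and colimits, and the first is closed under base change.
\item Regularity is Castelnuovo--Mumford regularity with respect to $\cO(1)$. We fix $\rho_X\geq1$ such that $\cO_X$ is $\rho_X$-regular.
\item We put $\cT_r=\Map(X,BSp(r))$ and $\cT_\infty=\Map(X,BSp)$. An extra index $c$ fixes $c_2$, so $\cT_c=\cT_{1,c}$.
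\item $H_d$ is the hyperbolic symplectic bundle $\cO(d)\oplus\cO(-d)$. It has $c_2=-d^2h^2$.
\end{itemize}

\section{Preliminaries}

\subsection{Topological realization}\label{real}
By a presheaf we mean a presheaf of spaces on the category of smooth affine schemes of finite type over $\C$. Stacks are regarded as presheaves. The \emph{realization} of a presheaf $U$ is
\[
|U|=\colim_{S\to U}S^{\an}.
\]
This functor preserves colimits and finite products, so it turns $\A^1$-homotopies into homotopies. It inverts \'etale-local equivalences, and it sends an algebraic stack locally of finite type, possibly singular, to its usual homotopy type. See \cite{DI} and \cite[Section 3]{Bl}. The homology of a stack means that of its realization.

Realization has the right adjoint $Y\mapsto\Map((-)^{\an},Y)$, and both functors preserve finite products. Hence realization commutes with the group completion $(-)^{\gp}$ of $E_\infty$-monoids. For the same reason it induces a colimit preserving functor from presheaves of connective spectra to connective spectra. We identify connective spectra with their infinite loop spaces.

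\subsection{Nowhere vanishing sections}
We use the case of $0$-jets of Aumonier's theorem.

\begin{thm}\cite[Theorem 1.1]{Au}\label{aum}
Let $G$ be an $N$-jet ample vector bundle on a smooth projective variety $Y$, with $\mathrm{rk}\,G>\dim Y$. The inclusion of the space of nowhere vanishing holomorphic sections of $G$ into the space of nowhere vanishing continuous sections is an isomorphism on $H_i$ for $i<N$.
\end{thm}

Recall that if $G$ is globally generated and $\cO(1)$ is very ample, then $G(N)$ is $N$-jet ample. We need Theorem \ref{aum} in families, where the spaces of holomorphic sections need not form a fibration. The following variant of the microfibration lemma of Weiss and Raptis \cite{Ra} deals with this.

\begin{lem}\label{fam}
Let $S$ be a complex manifold, $V$ an open subset of a holomorphic vector bundle over $S$, and $W\to S$ a fibre bundle. Let $f\colon V\to W$ be a map over $S$ such that every $f_b\colon V_b\to W_b$ is a homology $k$-equivalence.
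\begin{enumerate}
\item The map $f$ is a homology $k$-equivalence.
\item If the fibres $W_b$ are simply connected and the complement of $V$ is an analytic subset of codimension at least $2$, then $f$ is $k$-connected.
\end{enumerate}
\end{lem}

\begin{proof}
By passing to a good cover, we may assume that $S$ is contractible and $W=S\times\Gamma$. Let $\pi\colon V\to S$ be the projection and $N$ its complex fibre dimension, so that $\pi^!=\pi^*[2N]$. Let $A$ be the singular chain complex of $\Gamma$, placed in cohomological degrees $\leq0$.

The identity of $A$ is a class in $H^0(\Gamma,A)$. Its pull-back to $V$ is a morphism $\Z_V\to A_V$ in the derived category of sheaves. By Verdier duality this gives a morphism
\[
\varphi\colon R\pi_!\Z_V[2N]\to A_S .
\]
By base change for $R\pi_!$ and Poincar\'e duality on $V_b$, the stalk of $\varphi$ at $b$ is the map of chain complexes induced by $f_b$. So the cone of $\varphi$ has cohomology sheaves only in degrees $\leq-k-1$. It therefore has no nonzero morphism to $G_S[i]$, for any abelian group $G$ and any $i\leq k$.

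Applying $\mathrm{Hom}(-,G_S[i])$ to $\varphi$ gives $f^*\colon H^i(W,G)\to H^i(V,G)$. This map is thus bijective for $i<k$ and injective for $i=k$, which proves (1). In case (2) both $V$ and $W$ are simply connected, and Whitehead's theorem applies.
\end{proof}

\subsection{Symplectic bundles}\label{symp}
A \emph{symplectic bundle} is a vector bundle $F$ with a nondegenerate alternating form $\omega\colon F\otimes F\to\cO$. A nowhere vanishing section $s$ of $F(d)$ defines a monad
\[
\cO(-d)\xrightarrow{\ s\ }F\xrightarrow{\ \omega(s,-)\ }\cO(d).
\]
Its cohomology $s^\perp/s$ is a symplectic bundle with second Chern class $c_2(F)+d^2h^2$.

\begin{defn}
Let $\bd=(d_1,\ldots,d_m)$, and let $F_0$ be a symplectic bundle of rank $2m+2$. A \emph{$\bd$-reduction} of $F_0$ is a sequence $s_1,\ldots,s_m$, where $s_j$ is a nowhere vanishing section of $F_{j-1}(d_j)$ and $F_j=s_j^\perp/s_j$. The rank $2$ bundle $F_m$ is the \emph{reduced bundle}.
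\end{defn}

The same definitions make sense for topological bundles and continuous sections. The stabilizer of a line in $Sp_{2r}(\C)$ retracts onto its Levi subgroup $\C^*\times Sp_{2r-2}(\C)$. Hence $(F,s)\mapsto s^\perp/s$ is an equivalence from the space of topological pairs $(F,s)$ of rank $2r$ to $\cT_{r-1}$. Under this equivalence, forgetting $s$ becomes the map $\oplus H_d\colon\cT_{r-1}\to\cT_r$.

Let $\cZ_\bd$ be the space of topological symplectic bundles of rank $2m+2$ with a $\bd$-reduction. Taking the original bundle and the reduced bundle gives maps
\[
\cT_{m+1}\longleftarrow\cZ_\bd\xrightarrow{\ \simeq\ }\cT_1 .
\]

The map $\cT_r\to\cT_\infty$ is $(4r-3)$-connected, because $BSp(r)\to BSp$ is $(4r+3)$-connected. For $1\leq r\leq\infty$ the groups $\pi_5$ and $\pi_6$ of $BSp(r)$ are finite, so $\cT_{r,c}$ has finitely many components. Each of them is nilpotent with finitely generated homotopy groups. Hence $\cT_{r,c}$ has the homotopy type of a CW complex with finite skeleta.

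\subsection{$K$-theory}\label{kth}
Let $\cV(S)$ be the groupoid of vector bundles on $X\times S$, and let $\cB(S)$ be the groupoid of symplectic bundles. Both are $E_\infty$-monoids under direct sum. Let $C_2$ act on $\cV$ by duality, using the negative of the usual double dual isomorphism. Then $\cB=\cV^{hC_2}$.

Let $K(S)$ be the connective $K$-theory spectrum of $X\times S$ with the induced action. Let $GW(S)$ be the connective Grothendieck--Witt spectrum of symplectic bundles on $X\times S$ \cite{S1,S2}. There is a natural map $GW\to K^{hC_2}$ extending $\cB=\cV^{hC_2}$. We need four facts, in which $R$ denotes the henselization of a smooth variety at a closed point.

\begin{itemize}
\item[(K1)] The natural map $|K|\to\Map(X,\Z\times BU)$ is an equivalence. Indeed, $|K|$ is the semi-topological $K$-theory of $X$ \cite{Bl,AH}, and $K^{\mathrm{sst}}_i(X)\simeq ku^{-i}(X)$ for all $i\geq0$ on a rationally connected threefold \cite[Theorem 1.1]{Vo}.
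\item[(K2)] If $S$ is smooth affine or $S=\mathrm{Spec}\,R$, then $GW(S)\to\tau_{\geq0}K(S)^{hC_2}$ is an equivalence. This is \cite[Theorem 2.4]{BKSO}. It applies because $X\times S$ is a noetherian $\C$-scheme of finite dimension with an ample line bundle, whose residue fields have bounded cohomological dimension.
\item[(K3)] The map $K(\mathrm{Spec}\,\C)/2\to K(\mathrm{Spec}\,R)/2$ is an equivalence. This is henselian rigidity for the orientable theory $S\mapsto K_*(X\times S,\Z/2)$ \cite{HY}.
\item[(K4)] For the corresponding action on topological $K$-theory, the map $\Z\times BSp\to(\Z\times BU)^{hC_2}$ is an equivalence \cite{Ka}.
\end{itemize}

\section{Symplectic bundles of large rank}

In this section we prove Theorem \ref{C}. Put $|\cB_\infty|=\colim_r|\cB_r|$. We first identify this space with a group completion. We then identify the group completion with $|GW|$, and finally compute $|GW|$.

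We use the Rees construction, which deforms a bundle with a chain of subbundles over $\A^1$ to its associated graded bundle. For a symplectic bundle $F$ with isotropic subbundles $A_1\subset\cdots\subset A_p$, we apply it to
\[
A_1\subset\cdots\subset A_p\subset A_p^\perp\subset\cdots\subset A_1^\perp\subset F
\]
with weights $-p,\ldots,p$. The deformation is then symplectic. Its special fibre is the sum of $A_p^\perp/A_p$ and the hyperbolic bundles $H(A_i/A_{i-1})$, where $H(A)=A\oplus A^\vee$.

\begin{lem}\label{tel}
The natural map $\Z\times|\cB_\infty|\to|\cB|^{\gp}$ is an equivalence.
\end{lem}

\begin{proof}
Say that $x$ divides $y$ in the monoid $\pi_0|\cB|$ if $y=x+z$ for some $z$. We claim that the class of every symplectic bundle $F$ divides the class of a trivial bundle.

The graph of multiplication by $\sqrt{-1}$ is a Lagrangian subbundle of $F\oplus F$, so $[F]$ divides $[H(F)]$. By the Rees construction, $[H(-)]$ is additive on short exact sequences of vector bundles. For large $a$, the bundle $F$ is a quotient of $\cO(-a)^{\oplus N}$, which is a subbundle of a trivial bundle. The claim follows.

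Thus $|\cB|^{\gp}$ is obtained from $|\cB|$ by inverting $\cO^2$. The space $\Z\times|\cB_\infty|$ is the telescope of $\oplus\cO^2$. The telescope computes the localization if the cyclic permutation of $(\cO^2)^{\oplus3}$ gives a trivial loop in $|\cB|$ \cite[Proposition 5.1]{BEH}. This holds because the permutation lies in the connected group $Sp_6(\C)$.
\end{proof}

\begin{lem}\label{split}
The maps $|\cV|^{\gp}\to|K|$ and $|\cB|^{\gp}\to|GW|$ are equivalences.
\end{lem}

\begin{proof}
Let $\mathcal S_p(S)$ be the groupoid of chains $A_1\subset\cdots\subset A_p$ of vector bundles on $X\times S$, each a subbundle of the next. Let $\mathcal R_p(S)$ be the groupoid of symplectic bundles with a chain of $p$ isotropic subbundles. These form simplicial objects. The space $K(S)$ is the loop space of $\colim_p\mathcal S_p(S)$, and by \cite{S1} the space $GW(S)$ is the fibre of
\[
\colim_p\mathcal R_p(S)\to\colim_p\mathcal S_p(S).
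\]
Both terms are grouplike and the target is connected. So the two fibre sequences are cofibre sequences of connective spectra, and realization preserves them.

Now replace $\mathcal S_p$ and $\mathcal R_p$ by the full subgroupoids $\mathcal S_p^\oplus$ and $\mathcal R_p^\oplus$ on which the filtrations split. This amounts to using the split exact structure on vector bundles. The same constructions then give $\cV(S)^{\gp}$ and $\cB(S)^{\gp}$, by Quillen's theorem and its Hermitian analogue \cite[Appendix A]{S2}.

It remains to see that $\mathcal S_p^\oplus\to\mathcal S_p$ and $\mathcal R_p^\oplus\to\mathcal R_p$ become equivalences after realization. The Rees construction is functorial and preserves split filtrations. It shows that passing to the associated graded is an $\A^1$-homotopy equivalence from each of $\mathcal S_p^\oplus$, $\mathcal S_p$ to $\cV^p$, and from each of $\mathcal R_p^\oplus$, $\mathcal R_p$ to $\cV^p\times\cB$.
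\end{proof}

Realization does not commute with homotopy fixed points in general. In our case it does, because the Tate spectrum is \'etale-locally constant.

\begin{prop}\label{tate}
The map $|GW|\to\tau_{\geq0}\bigl(|K|^{hC_2}\bigr)$ is an equivalence.
\end{prop}

\begin{proof}
For a connective spectrum $E$ with a $C_2$-action, the norm gives a cofibre sequence
\[
E_{hC_2}\to\tau_{\geq0}E^{hC_2}\to\tau_{\geq0}E^{tC_2}.
\]
The Tate spectrum vanishes when $2$ acts invertibly on $E$. So an equivariant map which is an equivalence modulo $2$ induces an equivalence of Tate spectra.

Let $L$ be the cofibre of the map of presheaves $K_{hC_2}\to GW$. Since $K$ and $GW$ commute with filtered colimits of rings, the stalk of $L$ at a closed point with henselization $R$ is $L(\mathrm{Spec}\,R)$. By (K2) this is $\tau_{\geq0}K(\mathrm{Spec}\,R)^{tC_2}$. By (K3) it is therefore equivalent to $L(\mathrm{Spec}\,\C)$. Stalks at closed points detect \'etale-local equivalences on schemes of finite type over $\C$. We conclude that $L(\mathrm{Spec}\,\C)\to|L|$ is an equivalence. In the same way, (K3) shows that $K(\mathrm{Spec}\,\C)\to|K|$ is an equivalence modulo $2$.

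Realization commutes with homotopy orbits, so we have a map of cofibre sequences
\[
\begin{array}{ccccc}
|K|_{hC_2}&\longrightarrow&|GW|&\longrightarrow&|L|\\[2pt]
\|&&\downarrow&&\downarrow\\[2pt]
|K|_{hC_2}&\longrightarrow&\tau_{\geq0}|K|^{hC_2}&\longrightarrow&\tau_{\geq0}|K|^{tC_2}.
\end{array}
\]
The composite of the right vertical map with $L(\mathrm{Spec}\,\C)\simeq|L|$ is obtained by applying $\tau_{\geq0}(-)^{tC_2}$ to $K(\mathrm{Spec}\,\C)\to|K|$. So it is an equivalence, and hence the middle map is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Forgetting the algebraic structure commutes with duality and direct sums. This gives a commutative square of spaces
\[
\begin{array}{ccc}
|\cB|^{\gp}&\longrightarrow&(|\cV|^{\gp})^{hC_2}\\[2pt]
\downarrow&&\downarrow\\[2pt]
\Map(X,\Z\times BSp)&\longrightarrow&\Map(X,\Z\times BU)^{hC_2}.
\end{array}
\]
The top map is an equivalence by Lemma \ref{split} and Proposition \ref{tate}. The right map is an equivalence by Lemma \ref{split} and (K1), and the bottom map by (K4). So the left map is an equivalence, and Lemma \ref{tel} finishes the proof.
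\end{proof}

\section{Relation to rank $2$ bundles}

To perform several reductions in a row we must control the regularity of the reduced bundle. A linear bound is what lets us reach every large charge in Theorem \ref{A}.

\begin{lem}\label{reg}
Let $F$ be a $\rho$-regular symplectic bundle, let $d\geq\rho\geq\rho_X$, and let $s$ be a nowhere vanishing section of $F(d)$. Then $s^\perp/s$ is $11d$-regular.
\end{lem}

\begin{proof}
Since $F(\rho)$ is globally generated, we have surjections $\cO(-\rho)^{\oplus N}\to F\to\cO(d)$. Put $e=d+\rho\leq2d$, and let $t\geq8d$. The Koszul complex of the composite resolves $\cO(d+t)$. Its term in homological degree $j\geq0$ is a sum of copies of $\cO(d+t-(j+1)e)$. For $j\leq3$ this twist is at least $d\geq\rho_X$, so the term has no higher cohomology. It follows that $H^0(F(t))\to H^0(\cO(d+t))$ is surjective.

The bundles $F(t)$ and $\cO(t\pm d)$ have no higher cohomology. Hence $s^\perp(t)$ and $(s^\perp/s)(t)$ have none either. So $s^\perp/s$ is $(8d+3)$-regular.
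\end{proof}

We call $\bd=(d_1,\ldots,d_m)$ \emph{$\rho$-admissible} if $d_1\geq3\rho$ and $d_{j+1}\geq33d_j$ for all $j$. For a map of presheaves $U\to\cB_{m+1}$, let $U(\bd)$ be the presheaf of points of $U$ together with a $\bd$-reduction of the corresponding bundle. Let $U(\bd)^s$ be the locus where the reduced bundle is $\mu$-stable.

\begin{prop}\label{red}
For every $k$ there is an integer $\rho_k\geq\max(\rho_X,k+1)$ with the following property. Let $\rho\geq\rho_k$ and $m\geq1$. Let $U\to\cB_{m+1}$ be a map with values in the $\rho$-regular bundles, and let $\bd$ be $\rho$-admissible. Then all the reduced bundles are $11d_m$-regular, and
\[
|U(\bd)|\to|U|\times_{\cT_{m+1}}\cZ_\bd
\]
is a homology $k$-equivalence. If $\Pic(X)\simeq\Z$, the same holds for $U(\bd)^s$.
\end{prop}

\begin{proof}
We first treat one step. Let $U\to\cB_r$ take values in the $\rho$-regular bundles, with $r\geq2$, and let $d\geq3\rho$. Let $U'$ be the presheaf of points of $U$ with a nowhere vanishing section of $F(d)$. We claim that
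\begin{equation}\label{step}
|U'|\to|U|\times_{\cT_r}\cT_{r-1}
\end{equation}
is a homology $k$-equivalence, and that it is $k$-connected if $r\geq3$.

Both sides commute with colimits in $U$, so we may assume that $U$ is a smooth affine scheme $S$. By regularity, the spaces $H^0(F_b(d))$, $b\in S$, form a vector bundle, and $U'$ is an open subset of it. By \S\ref{symp}, the right side of \eqref{step} is the bundle over $S^{\an}$ whose fibre consists of the nowhere vanishing continuous sections of $F_b(d)$. The bundle $F_b(d)$ is $(d-\rho)$-jet ample, with $d-\rho>k$, and its rank is $2r>3$. So Theorem \ref{aum} and Lemma \ref{fam}(1) show that \eqref{step} is a homology $k$-equivalence.

Suppose $r\geq3$. By global generation, the sections having a zero form a subvariety of codimension at least $2r-3\geq3$. The space of sections of an $S^{4r-1}$-bundle over $X$ is simply connected. So Lemma \ref{fam}(2) applies, and the claim is proved.

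By Lemma \ref{reg} and admissibility, the claim applies to each of the $m$ steps of a $\bd$-reduction. The first $m-1$ steps give $k$-connected maps, which remain $k$-connected after base change. Writing $\bd'=(d_1,\ldots,d_{m-1})$, we obtain
\[
|U(\bd)|\to|U(\bd')|\times_{\cT_2}\cT_1\to|U|\times_{\cT_{m+1}}\cZ_\bd ,
\]
where $U(\bd')$ parametrizes the first $m-1$ sections. The first map is a homology $k$-equivalence and the second is $k$-connected. This proves the first assertion.

Now suppose $\Pic(X)\simeq\Z$. Then $X$ is Fano and the ample generator is effective. So a rank $2$ bundle with $c_1=0$ is $\mu$-stable exactly when it has no sections. Consider the last step, and write $F$ for the bundle of rank $4$, $\rho$ for its regularity bound, and $d\geq3\rho$ for the degree. We have $H^1(\cO(-d))=0$. Hence if $s^\perp/s$ has a nonzero section, then $\omega(s,u)=0$ for some nonzero $u\in H^0(F)$.

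Fix $u\neq0$, and choose $v\in H^0(F(\rho))$ with $\omega(v,u)\neq0$. The linear map $s\mapsto\omega(s,u)$ is injective on $v\cdot H^0(\cO(d-\rho))$, so its rank is at least $h^0(\cO(2\rho))$. On the other hand, four general sections of $F(\rho)$ give an injection $F\simeq F^\vee\to\cO(\rho)^{\oplus4}$. Letting $u$ vary, we see that the sections $s$ with $s^\perp/s$ not stable have codimension at least
\[
h^0(\cO(2\rho))-4h^0(\cO(\rho)).
\]
This tends to infinity with $\rho$. Choose $\rho_k$ so that it exceeds $k$ for all $\rho\geq\rho_k$. After these sections are removed, the maps on fibres in the last step are still homology $k$-equivalences. Stability is an open condition, so Lemma \ref{fam}(1) applies as before.
\end{proof}

\section{Moduli spaces of rank $2$ bundles}

\subsection{Stable bundles}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{C} and \S\ref{symp}, there are a finite complex $P$ and a map $P\to|\cB_{\infty,c}|$ whose composite to $\cT_{\infty,c}$ is $k$-connected. Since $P$ is finite, this map factors up to homotopy through $|U|$, where $U\subset\cB_m$ is the stack of $\rho$-regular bundles with $c_2=c$, for some $m\geq k$ and some $\rho$. We fix these data.

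Put $e_i=3\cdot33^{i-1}$ for $1\leq i\leq m+3$, and $A=\sum e_i^2$. Given a large integer $j$, let $t$ be the least positive integer with $At^2\geq j$. Then $0\leq At^2-j<2At$. By Lagrange's theorem we can write
\[
At^2-j=a_1^2+a_2^2+a_3^2+a_4^2,\qquad 0\leq a_i<\sqrt{2At}.
\]
Consider the map
\[
U\to\cB_{m+4},\qquad F\mapsto F\oplus H_{a_1}\oplus H_{a_2}\oplus H_{a_3}\oplus H_{a_4}.
\]
For large $j$ we have $t\geq\max(\rho,\rho_k,\rho_X+a_i)$, so this map takes values in the $t$-regular bundles. Their second Chern class is $c''=c-(At^2-j)h^2$. Adding a fixed bundle is a self-equivalence of $\cT_\infty$, and $\cT_{m+4}\to\cT_\infty$ is $(k+1)$-connected. Hence the composite $P\to|U|\to\cT_{m+4,c''}$ is $k$-connected.

The sequence $\bd=(te_1,\ldots,te_{m+3})$ is $t$-admissible, and the reduced bundles have second Chern class $c''+At^2h^2=c+jh^2$. By base change, the map
\[
P\times_{\cT_{m+4}}\cZ_\bd\to\cT_{c+jh^2}
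\]
is $k$-connected. It factors through $|U|\times_{\cT_{m+4}}\cZ_\bd$, whose homology therefore surjects onto that of $\cT_{c+jh^2}$ in degrees $\leq k$. By Proposition \ref{red}, the same is true of $|U(\bd)|$. The map $|U(\bd)|\to\cT_{c+jh^2}$ factors through $|\mathrm{Bun}_{c+jh^2}|$, which proves the first assertion. For the second, use $U(\bd)^s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{taut}]
The group $H^4(X,\Z)/\Z h^2$ is finite. So Theorem \ref{A} shows that $H^i(\cT_c,\Q)\to H^i(M_c,\Q)$ is injective for $i\leq k$ whenever $c\cdot h$ is large. The space $BSU(2)$ is rationally $K(\Q,4)$. Hence each component of $\cT_c$ is rationally $\prod_{i=1}^4K(H^{4-i}(X,\Q),i)$, and its cohomology is free on the classes $\mu(\gamma)$. On $V_4$ we have $b_0=b_2=1$, $b_1=0$ and $b_3=4$, and $\cT_c$ is not empty for any $c_2\geq2$ by \cite{Fa}.
\end{proof}

\begin{rem}
Some hypothesis on $X$ is necessary. On any smooth projective threefold, $\mu$ gives a morphism of mixed Hodge structures $H^3(X,\Q)(1)\to H^1(M_c,\Q)$. The target has no part of type $(2,-1)$. So if $h^{3,0}(X)\neq0$ and $\cT_c$ is not empty, then $H_1(M_c)\to H_1(\cT_c)$ is never surjective.
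\end{rem}

\subsection{Framed bundles and grafting}
Write $C=\{f_1=f_2=0\}$ with $f_i\in H^0(\cO(1))$. Fix $g_1,g_2\in H^0(\cO(1))$ with no common zero on $C$. A \emph{framing} of a symplectic bundle $E$ of rank $2$ is a symplectic isomorphism $E|_C\simeq\cO_C^2$. Let $\cT^C=\bigsqcup_c\cT_c^C$ be the space of framed topological bundles.

\begin{lem}\label{bdd}
The stack $M^C_c$ is an algebraic space of finite type.
\end{lem}

\begin{proof}
Let $E$ be framed and let $L\to E$ be a nonzero map from a line bundle. Let $j\geq0$ be its order of vanishing along $C$. It induces a nonzero map from $L|_C$ to $E\otimes I_C^j/I_C^{j+1}$, which is a sum of copies of $\cO_C(-j)$. So $L\cdot h^2\leq0$. Thus $E$ is $\mu$-semistable, and the framed bundles with $c_2=c$ form a bounded family \cite[Theorem 3.3.7]{HL}. The same argument shows that a section of $E$ or of $\mathcal End(E)$ which vanishes on $C$ is zero. In particular framed bundles have no nontrivial automorphisms.
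\end{proof}

\begin{lem}\label{frame}
Base change along $\cT^C\to\cT_1$ preserves homology $k$-equivalences. The homology groups of $\cT^C_c$ are finitely generated.
\end{lem}

\begin{proof}
The space $\cT^C$ is the fibre of the restriction map $\cT_1\to\Map(C,BSU(2))$. The target is simply connected, because $BSU(2)$ is $3$-connected. So the Serre spectral sequence of any base change of $\cT^C\to\cT_1$ has constant coefficients. Its relative version gives the first assertion. The second follows from \S\ref{symp}, since the fibre $\Map(C,SU(2))$ has finitely generated homology groups.
\end{proof}

\begin{defn}
Let $E$ be a symplectic bundle of rank $2$, let $d\geq1$, and let $s$ be a section of $E(d)$ with no zero on $C$. Then $\tilde s=(s,f_1^d,f_2^d)$ is a nowhere vanishing section of $(E\oplus\cO^2)(d)$. The \emph{graft} of $(E,s)$ is the bundle $G(E,s)=\tilde s^\perp/\tilde s$.
\end{defn}

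Along $C$ we have $\tilde s=(s,0,0)$, so $G(E,s)|_C$ is identified with the summand $\cO_C^2$. Thus the graft has a canonical framing, whether or not $E$ is framed.

Suppose that $E$ is framed. We call $s$ \emph{standard} if $s|_C=(g_1^d,g_2^d)$. Let $d$ be so large that all the bundles in $M^C_c$ are $d$-regular. The Koszul resolution of $I_C$ gives $H^1(E\otimes I_C(d))=0$. So the standard sections form a bundle of affine spaces over $M^C_c$. Grafting therefore defines a homotopy class of maps
\[
\sigma_d\colon|M^C_c|\to|M^C_{c+d^2h^2}|.
\]
Using continuous sections, we get in the same way a compatible map $\sigma_d^{\tp}\colon\cT^C_c\to\cT^C_{c+d^2h^2}$.

Let $\cY_d$ be the space of topological pairs $(E,s)$, where $s$ is a section of $E(d)$ with no zero on $C$. Choosing a standard section and then grafting, we factor $\sigma_d^{\tp}$ as
\[
\cT^C\xrightarrow{\ a\ }\cY_d\xrightarrow{\ G\ }\cT^C .
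\]

\begin{lem}\label{equiv}
The maps $a$, $G$ and $\sigma_d^{\tp}$ are equivalences.
\end{lem}

\begin{proof}
The map $a$ lies over $\cT_1$. Extending a section from $C$ to $X$ is a contractible choice. So on fibres, $a$ is the map from framings of $E$ to nowhere vanishing sections of $E(d)|_C$. This is an equivalence, because the orbit map $SL_2(\C)\to\C^2\setminus0$ is a homotopy equivalence.

Let $N$ be a closed tubular neighbourhood of $C$. Up to a contractible choice, a framing extends to a trivialization over $N$. So $\cT^C$ is the space of bundles on $X\setminus\mathrm{int}\,N$ with a trivialization on $\partial N$. In the trivialization over $N$, take for $s$ one fixed standard section supported in the interior of $N$. Outside its support, $G(E,s)$ is canonically $E$. Over $N$ it is a fixed framed bundle, independent of $E$. Extend the framing of this bundle to a trivialization over $N$. On $\partial N$ the new trivialization differs from the old one by a fixed map $\partial N\to SL_2(\C)$. Thus $\sigma_d^{\tp}$ composes the boundary trivialization with a fixed map, and this operation is invertible. It follows that $G$ is an equivalence too.
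\end{proof}

\begin{thm}\label{precise}
Fix $c$ and $k$. There are integers $m$ and $\rho$ with the following property. Let $(d_1,\ldots,d_{m+1})$ be any $\rho$-admissible sequence for which the composite
\[
\sigma=\sigma_{d_{m+1}}\circ\cdots\circ\sigma_{d_1}\colon|M^C_c|\to|M^C_{c'}|,\qquad c'=c+\textstyle\sum d_j^2h^2,
\]
is defined. Then for $i\leq k$:
\begin{enumerate}
\item the kernel of $\sigma_*$ on $H_i(M^C_c)$ equals the kernel of $H_i(M^C_c)\to H_i(\cT^C_c)$;
\item the map $H_i(M^C_{c'})\to H_i(\cT^C_{c'})$ is surjective.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: the choice of $m$ and $\rho$.}
Let $m\geq1$, and let $\rho\geq\rho_{k+1}$ be so large that all the bundles in $M_c^C$ are $\rho$-regular. Let $U\subset\cB_{m+1}$ be the stack of $\rho$-regular bundles with $c_2=c$. Put
\[
Q=|U|\times_{\cT_{m+1}}\cT^C,
\]
where $\cT^C\to\cT_{m+1}$ is the map $E\mapsto E\oplus\cO^{2m}$. The same formula gives a factorization
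\[
|M^C_c|\xrightarrow{\ \alpha\ }Q\xrightarrow{\ \beta\ }\cT^C_c
\]
of the forgetful map.

Filtered colimits commute with fibre products. So by Theorem \ref{C}, the colimit of the spaces $Q$ over $m$ and $\rho$ is $\cT^C_c$. The groups $H_i(M^C_c)$ and $H_i(\cT^C_c)$ are finitely generated, by Lemmas \ref{bdd} and \ref{frame}. We can therefore fix $m$ and $\rho$ so that, in degrees $\leq k$,
\begin{equation}\label{choice}
\ker\alpha_*=\ker(\beta\alpha)_*\qquad\text{and}\qquad\beta_*\text{ is surjective.}
\end{equation}
Note that $Q$ does not depend on the integers $d_j$.

\emph{Step 2: an algebraic model for $Q$.}
Write $\bd=(d_1,\ldots,d_m)$ and $d=d_{m+1}$. Let $Y$ be the presheaf of points of $U(\bd)$, with reduced bundle $E$, together with a section of $E(d)$ having no zero on $C$. Its topological counterpart is $\cZ^+=\cZ_\bd\times_{\cT_1}\cY_d$. We claim that both maps
\[
|Y|\to|U(\bd)|\times_{\cT_1}\cY_d\to|U|\times_{\cT_{m+1}}\cZ^+
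\]
are homology $(k+1)$-equivalences.

For the second map, this follows from Proposition \ref{red} and Lemma \ref{frame}, since $\cY_d\simeq\cT^C$ over $\cT_1$. For the first, recall that $E$ is $11d_m$-regular and $d\geq33d_m$. Hence $H^0(E(d))\to H^0(E(d)|_C)$ is surjective, and $E(d)|_C$ is $(k+2)$-jet ample. By Theorem \ref{aum} on the curve $C$, the map on fibres over each point of $U(\bd)$ is a homology $(k+1)$-equivalence. We conclude by Lemma \ref{fam}(1), reducing to a smooth affine base as in the proof of Proposition \ref{red}.

Let $\widetilde\cT$ be the space of framed topological bundles $E_0$ with successive standard sections $s_j$ of $E_{j-1}(d_j)$, $1\leq j\leq m+1$, where $E_j=G(E_{j-1},s_j)$. The projection $\widetilde\cT\to\cT^C$ is an equivalence. The sections $\tilde s_1,\ldots,\tilde s_m$, extended by zero, form a $\bd$-reduction of $E_0\oplus\cO^{2m}$ with $j$-th term $E_j\oplus\cO^{2m-2j}$. Together with $s_{m+1}$, they define a map
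\[
\gamma\colon\widetilde\cT\to\cZ^+
\]
over $\cT_{m+1}$. Its composite with $\cZ^+\simeq\cY_d\xrightarrow{G}\cT^C$ is $\sigma^{\tp}=\sigma^{\tp}_{d_{m+1}}\circ\cdots\circ\sigma^{\tp}_{d_1}$. So $\gamma$ is an equivalence by Lemma \ref{equiv}. It identifies $Q$ with $|U|\times_{\cT_{m+1}}\cZ^+$, and we obtain a homology $(k+1)$-equivalence
\[
\theta\colon|Y|\to Q .
\]

\emph{Step 3: conclusion.}
Let $\widetilde M$ be the algebraic counterpart of $\widetilde\cT$ over $M^C_c$. It is a tower of affine bundles, so $|\widetilde M|\simeq|M^C_c|$. The formula for $\gamma$ defines an algebraic map $\iota\colon\widetilde M\to Y$, and grafting defines $G\colon Y\to M^C_{c'}$. By construction,
\[
G\iota\simeq\sigma,\qquad\theta\iota\simeq\alpha,
\]
and the composite $|Y|\xrightarrow{G}|M^C_{c'}|\to\cT^C_{c'}$ is homotopic to $\sigma^{\tp}\beta\theta$.

Let $i\leq k$, so that $\theta_*$ is an isomorphism on $H_i$. If $z\in H_i(M^C_c)$ maps to zero in $H_i(\cT^C_c)$, then $\alpha_*z=0$ by \eqref{choice}. Hence $\iota_*z=0$, and so $\sigma_*z=0$. The converse holds because $\sigma^{\tp}$ is an equivalence. This proves (1). By \eqref{choice} the map $(\sigma^{\tp}\beta\theta)_*$ is surjective, which proves (2).
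\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Theorem \ref{precise} to $c$ with $k=0$, then to the resulting class $c'$ with $k=1$, and so on. Concatenate the grafting maps, and identify all the spaces $\cT^C_{c(n)}$ with $\cT^C_c$ by Lemma \ref{equiv}. Part (1) of Theorem \ref{precise} shows that the map on the direct limit is injective. Part (2) shows that it is surjective.
\end{proof}

\begin{rem}
If $\Pic(X)\simeq\Z$, Theorem \ref{B} also holds for the open subspaces of $\mu$-stable framed bundles, because $\sigma_d$ takes values in them. Indeed, a section of $G(E,s)$ lifts to $(u,x,y)\in H^0(E)\oplus\C^2$ with $\omega(s,u)+yf_1^d-xf_2^d=0$. The sections $g_1^d$ and $g_2^d$ are linearly independent on $C$, so the constant vector $u|_C$ is zero. Then $u=0$ by the proof of Lemma \ref{bdd}, and hence $x=y=0$.
\end{rem}

\end{document}
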